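# Artin groups that are not virtually CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there are Artin groups none of whose finite-index subgroups acts properly and cocompactly on a CAT(0) space. The simply laced Artin group of any regular graph of large enough degree and girth is an example, and in a natural probabilistic sense so is almost every Artin group. The obstruction lies in the subgroups of types $D_n$ and $\tilde D_n$. It comes from two incompatible estimates for the angle between a standard generator and a full twist.

**AMS Classification:** 20F36, 20F67. **Keywords:** Artin groups, braid groups, CAT(0) groups.

## 1 Introduction

This paper is about the extent to which Artin groups are nonpositively curved. A Coxeter diagram has a finite set $S$ of nodes and a label $m_{st}\in\{2,3,\ldots,\infty\}$ for each pair of them, and two nodes are joined if their label is not 2. Its Artin group $\mathcal A$ is generated by $S$, with a relation $sts\cdots=tst\cdots$, having $m_{st}$ letters on each side, for every finite label. The subgroup $\mathcal A_T$ generated by $T\subseteq S$ is the Artin group of the subdiagram $T$, and $\mathcal A_T\cap\mathcal A_U=\mathcal A_{T\cap U}$ [16]. A subdiagram is spherical if its Coxeter group is finite. We regard an ordinary graph as a diagram whose edges have label 3.

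A group is CAT(0) if it acts geometrically, that is, properly and cocompactly by isometries, on a proper CAT(0) space. Charney [7] asked which Artin groups are CAT(0), and it was conjectured that all of them are (see [14]). This holds for right-angled Artin groups [8], for Artin groups with all labels at least 5 [14], and for some small braid groups [4]. A recent preprint of OpenAI [17] gives a counterexample on 116 generators.

That argument depends on conjugate elements having equal translation lengths, so it does not apply to subgroups of finite index. In such a subgroup a conjugacy class can split into arbitrarily many classes, whose lengths need not be comparable. On the other hand, geometric descriptions of Artin groups often hold only up to finite index. An example is Allcock's description [1] of $\mathcal A(D_n)$ and $\mathcal A(\tilde D_n)$ by braids in orbifolds. The natural remaining form of the conjecture is therefore that every Artin group is *virtually* CAT(0), meaning that it has a CAT(0) subgroup of finite index. We will show that this is false, and indeed typically false.

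Call a finite connected graph *large* if it is regular of degree at least $10^9$ and has girth at least 500. Such graphs exist by [11].

**Theorem 1.1.** *The Artin group of a large graph is not virtually CAT(0).*

**Theorem 1.2.** *Fix a probability distribution on $\{2,3,\ldots,\infty\}$ under which 2 and 3 have positive probability, and use it to choose independently the labels of a diagram with $n$ nodes. The probability that the Artin group is virtually CAT(0) tends to 0 as $n\to\infty$.*

This is the random model of [10] with constant probabilities. The situation is different if the range of the labels grows quickly with $n$, as it may in [13], since then small labels disappear and [14] applies.

Both theorems follow from one criterion. We call $T\subseteq S$ *closed* if there is a set $F\subseteq S$ such that, for every $q\geq1$, the centralizer of $\{u^q\mid u\in F\}$ in $\mathcal A$ is $\mathcal A_T$.

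**Theorem 1.3.** *Suppose that the diagram of $\mathcal A$ has a large graph $\Lambda$ as a full subdiagram, and that every set of at most 500 nodes of $\Lambda$ is closed. Then $\mathcal A$ is not virtually CAT(0).*

The proof occupies sections 2–4. There we assume the hypotheses of theorem 1.3, write $d$ for the degree of $\Lambda$, and suppose that a subgroup $G$ of finite index $q$ acts geometrically on a proper CAT(0) space $X$. We may take $G$ to be normal.

For $g\in\mathcal A$ let $|g|$ be the translation length of $g^q$, divided by $q$. If $H\subseteq\mathcal A$ is finitely generated and abelian, then by the flat torus theorem [5, II.7.1] this function extends to a Euclidean norm on $H\otimes\mathbb R$. So any two commuting elements have an inner product $\langle g,h\rangle$, and we treat commuting elements as vectors. For $\omega\in\mathcal A$ we set
$$\langle g,h\rangle_\omega=\langle\omega g\omega^{-1},\omega h\omega^{-1}\rangle .$$
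This depends only on the image of $\omega$ in the finite group $\mathcal A/G$. It is the inner product belonging to another geometric action of $G$, so whatever we prove about $\langle\ ,\ \rangle$ holds for every $\langle\ ,\ \rangle_\omega$.

We will choose at random an element $\omega$ and a subdiagram $D_N$ of $\Lambda$, and estimate the correlation between a generator and the full twist of $\mathcal A(D_N)$. In section 2 we show that it is at least of order $N^{-1}$. In section 3 we use the subgroups $\mathcal A(\tilde D_n)$ to obtain inequalities between angles, which hold outside a small set of exceptions. In section 4 we iterate these inequalities, and find that the correlation is at most of order $N^{-3/2}$ when $d$ is large. Neither estimate depends on $q$. Section 5 shows that the subsets we need are closed.

Several ingredients are taken from [17]: the linear computation of inner products along a long chain of generators, the use of centralizers to obtain cocompact subgroups, and the use of a circuit of flat sectors with total angle less than $2\pi$. Angle conditions of this kind appear earlier, in dimension two, in [3] and [9]. The new ingredients are the averaging, the inequalities in type $\tilde D_n$, and the growth estimate of section 4.

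The proof of theorem 1.1 quotes one result from the preprint [18], and so does that of theorem 1.2 when the label $\infty$ has probability zero. Theorem 1.3 and the rest of theorem 1.2 use only published results, and they already disprove the virtual conjecture.

## 2 The spherical subgroups $\mathcal A(D_n)$

If $U\subseteq\Lambda$ is connected and spherical, we write $\Delta_U$ for the fundamental element of $\mathcal A_U$, and call $z_U=\Delta_U^2$ a *twist*. It is central in $\mathcal A_U$ [6]. Thus $z_U$ and $z_V$ commute if $U$ and $V$ are nested, or are disjoint and unjoined. The twist of a single node $s$ is $s^2$.

We will need to know that twists are independent. Let $W$ be the Coxeter group and $R$ its set of reflections. The assignment $s\mapsto(e_s,s)$ defines a homomorphism $\mathcal A\to\mathbb Z^{(R)}\rtimes W$, because the first coordinate of the image of a reduced word is the sum of its inversions. It carries $z_U$ to $2\sum e_r\in\mathbb Z^{(R)}$, summed over the reflections of the Coxeter group of $U$. One of these reflections, that in the highest root, has support exactly $U$. Therefore *the twists have linearly independent images in $\mathbb Z^{(R)}$.*

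A *chain* of length $n\geq4$ is a sequence $s_1,\ldots,s_n$ of nodes of $\Lambda$ forming a subdiagram $D_n$, with $s_1$ and $s_2$ joined to $s_3$, and $s_k$ joined to $s_{k+1}$ for $k\geq3$. By the girth condition, the chains of length $n\leq498$ are obtained by choosing $s_3$, choosing three distinct neighbors $s_1,s_2,s_4$ of it, and continuing from $s_4$ in any way without backtracking.

Given a chain, we write $\Delta_k$ for the fundamental element of $\langle s_1,\ldots,s_k\rangle$, and $z_k=\Delta_k^2$ for $k\geq3$. The usual reduced word for the longest element of $W(D_k)$ gives
$$\Delta_k=(s_1s_2)\,t_3\cdots t_k,\qquad t_3=s_3s_1s_2s_3,\qquad t_{j+1}=s_{j+1}t_js_{j+1}.\tag{2.1}$$
In particular $z_k$ is a positive word of length $2k(k-1)$. Conjugation by $\Delta_3$ exchanges $s_1$ and $s_2$, so $t_3$ commutes with $s_1s_2$.

It helps to keep in mind the pictures of [1], in which these elements are braids in a plane with a cone point of order 2. There $s_k$ exchanges strands $k-1$ and $k$ for $k\geq3$, and $z_k$ turns the first $k$ strands twice around the cone point.

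For a subgroup $K$ of $\mathcal A$, let $[g,h]_K$ be the average of $\langle g,h\rangle_\omega$ over $\omega\in K/(K\cap G)$. We omit the subscript when $K=\mathcal A$.

**Lemma 2.1.** *For $z\in K$, the function $\phi(g)=[z,g]_K$ is a homomorphism from the centralizer $C$ of $z$ in $K$ to $\mathbb R$.*

**Proof:** We may suppose $|z|>0$, since otherwise $\phi=0$. The minimal set of $z^q$ splits as $Y\times\mathbb R$. Each $g\in C\cap G$ preserves the splitting and acts on $\mathbb R$ by a translation $\tau(g)$ [5, II.6.8]. Expanding $|z^qg|^2$ shows that $\langle z,g\rangle=|z|\,\tau(g)$, which is additive in $g$. The same applies for every $\omega$, so $\phi$ is a homomorphism on $C\cap G$.

On all of $C$, the function $\phi$ is invariant under conjugation and satisfies $\phi(g^j)=j\phi(g)$. The transfer of $g$ to $C\cap G$ is a product of conjugates of powers of $g$, whose exponents sum to $[C:C\cap G]$. Composing the transfer with $\phi|_{C\cap G}$ therefore gives $[C:C\cap G]\,\phi$, and so this function is a homomorphism. $\square$

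The nodes of $\Lambda$ are conjugate in $\mathcal A$ and have infinite order. Hence $L=[s,s]$ is positive and does not depend on $s\in\Lambda$. In lemma 3.3 we will show, without using the next theorem, that distinct unjoined nodes of $\Lambda$ are orthogonal. Granting this, we obtain our first estimate.

**Theorem 2.2.** *Let $N\geq3$. For every chain of length $2N-2$,*
$$[z_N,z_N]=2N(N-1)\,[s_N,z_N]\qquad\text{and}\qquad[s_N,z_N]\geq L .$$

**Proof:** For $3\leq k\leq 2N-2$, lemma 2.1 shows that $[z_k,\cdot\,]$ is a homomorphism on $\langle s_1,\ldots,s_k\rangle$. The generators of this group are conjugate in it, so they all receive the same value $c_k$. Thus $[z_k,z_k]=2k(k-1)c_k$. This proves the first assertion, and shows that $c_k\geq0$.

Now consider the homomorphism $\phi=[s_1s_2,\cdot\,]$ on the centralizer of $s_1s_2$. This centralizer contains $t_3,s_4,s_5,\ldots$. By orthogonality, $\phi(s_1s_2)=2L$, and $\phi(s_j)=0$ for $j\geq4$. So $\phi(t_j)=\phi(t_3)$ for every $j$, and (2.1) gives
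$$c_k=\tfrac12\phi(z_k)=2L+(k-2)\phi(t_3).$$
Therefore $c_N=\frac12(2L+c_{2N-2})\geq L$. $\square$

## 3 The affine subgroups $\mathcal A(\tilde D_n)$

In this section $T$ denotes a subdiagram of $\Lambda$ of one of two kinds. Either $T=\tilde D_n$ with $4\leq n\leq499$, or $T$ consists of two disjoint unjoined copies of $\tilde D_4$, in which case we set $n=8$. Paolini and Salvetti [19] proved that the Salvetti complex of an affine Artin group is aspherical. For $\tilde D_n$ this complex has dimension $n$, so in both cases $\mathcal A_T$ has cohomological dimension at most $n$.

**Lemma 3.1.** *Let $Z$ be a set of $n-2$ commuting twists in $\mathcal A_T$. Let $x_1,\ldots,x_p$, with $p\geq4$ and subscripts modulo $p$, be distinct further twists in $\mathcal A_T$, such that $x_i$ commutes with $Z$ and with $x_{i+1}$. Write $\bar x_i$ for the component of $x_i$ orthogonal to $Z$. Then for all signs $\varepsilon_i=\pm1$,*
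$$\sum_{i=1}^p\angle(\varepsilon_i\bar x_i,\ \varepsilon_{i+1}\bar x_{i+1})\geq2\pi .$$
*If $p=4$ then all these angles are right angles.*

**Proof:** Since $T$ is closed, $G_T=G\cap\mathcal A_T$ is the centralizer in $G$ of a finite set $\Phi\subseteq G$. For large $r$ the set
$$X_T=\{x\in X\mid \operatorname{dist}(x,fx)\leq r\text{ for all }f\in\Phi\}$$
is nonempty, closed, convex and $G_T$-invariant. The action of $G_T$ on it is cocompact, by a standard argument [20]. Namely, let $B$ be a compact set whose $G$-translates cover $X$. If $gB$ meets $X_T$, then properness leaves only finitely many possibilities for the tuple $(g^{-1}fg)_{f\in\Phi}$, and hence for the coset $G_Tg$.

By [12], the visual boundary $\partial X_T$ has some finite covering dimension $j$, and its reduced Čech cohomology is nonzero in degree $j$. This cohomology group is $H^{j+1}(G_T;\mathbb ZG_T)$; see also [2]. So $\dim\partial X_T\leq n-1$.

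Replace all the given twists by their $q$th powers. The minimal set of $Z$ in $X_T$ splits as $Y\times\mathbb R^{n-2}$. The group $H_i=\langle Z,x_i,x_{i+1}\rangle$ is free abelian of rank $n$. It acts cocompactly by translations on a flat $E_i\times\mathbb R^{n-2}$, where $E_i$ is a flat plane in $Y$. The boundary of this flat is the unit sphere of $H_i\otimes\mathbb R$, and $\partial E_i$ is the circle orthogonal to $Z$. In $\partial E_i$ take the shorter arc from the direction of $\varepsilon_i\bar x_i$ to that of $\varepsilon_{i+1}\bar x_{i+1}$. These arcs form a closed curve $c$ in $\partial Y$, and its length in the angular metric is the sum in question.

We claim that $c$ is embedded. By properness, a ray at bounded distance from an $H_i$-orbit and from an $H_j$-orbit is at bounded distance from an orbit of $H_i\cap H_j$. By the independence of twists, $H_i\cap H_j$ is generated by the generators common to $H_i$ and $H_j$. So consecutive arcs meet only at their common endpoint, and other pairs of arcs are disjoint.

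Suppose that $c$ has length less than $2\pi$. The angular metric on $\partial Y$ is CAT(1), and $c$ lies in a ball of radius less than $\pi$, so $c$ is null-homotopic. The homotopy is also continuous in the visual topology [5, II.1.4, II.9.7, II.9.13]. Hence the embedded $(n-1)$-sphere
$$\Sigma=c*S^{n-3}\subseteq\partial Y*S^{n-3}\subseteq\partial X_T$$
is null-homotopic in $\partial X_T$. But in a compact metric space of dimension at most $n-1$, every map from a closed subset to $S^{n-1}$ extends to the whole space [15, theorem VI 4]. So $\Sigma$ is a retract of $\partial X_T$, a contradiction.

For the last assertion, write the $i$th angle as $\pi/2-\varepsilon_i\varepsilon_{i+1}\theta_i$. When $p=4$ the inequality says that $\sum\varepsilon_i\varepsilon_{i+1}\theta_i\leq0$ for all signs. This sum has average zero over all choices of signs, so it vanishes identically. Therefore every $\theta_i$ is zero. $\square$

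Let $\mathcal B$ be a set of $n$ commuting twists in $\mathcal A_T$. A *flip* of $x\in\mathcal B$ is a twist $x'\notin\mathcal B$ in $\mathcal A_T$ that commutes with the members of $\mathcal B$ other than $x$.

**Lemma 3.2.** *Let $\mathcal B=I\sqcup J\sqcup O$. Suppose that a flip has been chosen for each member of $I\cup O$, and that $x'$ and $y'$ are distinct and commute whenever $x\in I$ and $y\in O$. Then after projecting to the orthogonal complement of $J$, the members of $I$ are orthogonal to those of $O$.*

**Proof:** Apply lemma 3.1 to the cycle $x,y,x',y'$, with $Z=\mathcal B-\{x,y\}$. It shows that the components of $x$ and $y$ orthogonal to $Z$ are orthogonal to each other. Equivalently, the $(x,y)$ entry of the inverse of the Gram matrix of $\mathcal B$ vanishes. So the principal submatrix of this inverse indexed by $I\cup O$ is block diagonal. The inverse of that submatrix is the Gram matrix of the projected vectors. $\square$

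For example, take a chain of length $n$, and add a second node $s_n'$ joined to $s_{n-1}$, so as to form $\tilde D_n$. Let $z_n'$ be the twist of $\{s_1,\ldots,s_{n-1},s_n'\}$. The set $\mathcal B=\{s_1^2,s_2^2,z_3,\ldots,z_n\}$ has the flips
$$s_1^2\mapsto z_{\{s_2,s_3\}},\qquad s_2^2\mapsto z_{\{s_1,s_3\}},\qquad z_j\mapsto s_{j+1}^2\quad(3\leq j<n),\qquad z_n\mapsto z_n'.\tag{3.1}$$
We write $V_k$ for the span of $s_1,s_2,z_3,\ldots,z_k$.

Two nodes of $\Lambda$ have at most one common neighbor. This has the following consequence, which we will use twice.

> $(*)$ If $U\subseteq\Lambda$ and $v\in\Lambda-U$, then all but at most $2|U|$ of the neighbors of $v$ in $\Lambda$ lie outside $U$ and are unjoined to $U$.

**Lemma 3.3.** *(i) If $U,V\subseteq\Lambda$ are connected, spherical, disjoint and unjoined, then $\langle z_U,z_V\rangle=0$.*

*(ii) For a chain of length $n\leq498$ and $3\leq k\leq n$, the component of $z_n$ orthogonal to $z_k$ is orthogonal to $V_k$ and to $s_k$.*

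**Proof:** (i) First let $s,t$ be distinct unjoined nodes. By $(*)$ they are end nodes of two disjoint unjoined copies of $\tilde D_4$. Use (3.1) in each copy, with $s$ and $t$ in the role of $s_1$. Lemma 3.2, with $J$ empty, gives $\langle s,t\rangle=0$. As always, this holds for every $\omega$.

In general let $K=\mathcal A_U\times\mathcal A_V$. Both twists are central in $K$, so $\langle z_U,z_V\rangle=[z_U,z_V]_K$. Applying lemma 2.1 in each variable in turn expresses this as a sum of terms $[s,t]_K$ with $s\in U$ and $t\in V$. These all vanish.

(ii) We may suppose $k<n$. Use (3.1) with
$$I=\{s_1^2,s_2^2,z_3,\ldots,z_{k-1}\},\qquad J=\{z_k\},\qquad O=\{z_{k+1},\ldots,z_n\}.$$
The flips of $I$ lie in $\langle s_1,\ldots,s_k\rangle$, while those of $O$ lie outside this group and centralize it. So by lemma 3.2, the component $v$ of $z_n$ orthogonal to $z_k$ is orthogonal to $V_k$.

Finally, $s_k=gs_1g^{-1}$ for some $g\in\langle s_1,\ldots,s_k\rangle$. Since $g$ commutes with $z_k$ and $z_n$, the inner product $\langle\ ,\ \rangle_g$ yields the same vector $v$. Hence $\langle v,s_k\rangle=\langle v,s_1\rangle_g=0$. $\square$

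Now consider a chain of length $k+2$, with $3\leq k\leq248$, and let bars denote components orthogonal to $V_k$. By lemma 3.3(i), $s_{k+2}$ is already orthogonal to $V_k$. Define $\alpha,\beta\in[0,\pi/2]$ by
$$\sin\alpha=|\cos\angle(\bar z_{k+1},\bar z_{k+2})|,\qquad\sin\beta=|\cos\angle(s_{k+2},\bar z_{k+2})|.$$
We call the chain *tame* if $\alpha+\beta\leq\pi/4$, and *$\omega$-tame* if this holds for $\langle\ ,\ \rangle_\omega$. The next theorem says in two ways that nearly all chains are tame.

**Theorem 3.4.** *Let $s_1,\ldots,s_{k+2}$ and $s_1',\ldots,s_{k+2}'$ be chains, with $3\leq k\leq248$. At least one of them is tame if either*

*(i) they differ in the last node and nowhere else, or*

*(ii) $s_{k+2}=s_{k+2}'$ and $s_{k+1}\neq s_{k+1}'$.*

**Proof:** We put primes on everything belonging to the second chain. In case (i) the union of the chains is a subdiagram $\tilde D_{k+2}$. We apply lemma 3.1 with $Z=\{s_1^2,s_2^2,z_3,\ldots,z_k\}$ and the cycle
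$$s_{k+2}^2,\quad z_{k+2},\quad z_{k+1},\quad z_{k+2}',\quad (s_{k+2}')^2 .$$

In case (ii) the girth condition shows that the union is a subdiagram $\tilde D_{2k+2}$. We take $Z$ to consist of $s_1^2,s_2^2,z_3,\ldots,z_k$ and their primed counterparts, and use the cycle
$$z_{k+1},\quad z_{k+2},\quad s_{k+2}^2,\quad z_{k+2}',\quad z_{k+1}' .$$
By lemma 3.3(i), $V_k'$ is orthogonal to $V_{k+2}$ and to $s_{k+2}$, and symmetrically. So projecting away from $Z$ gives the same barred vectors as in the definition of tameness.

In either case, lemma 3.3(i) shows that the first and last members of the cycle have orthogonal projections. We can choose the signs so that none of the other four angles is obtuse. Then lemma 3.1 reads
$$5\pi/2-(\alpha+\beta+\alpha'+\beta')\geq2\pi .$$
Thus one of $\alpha+\beta$ and $\alpha'+\beta'$ is at most $\pi/4$. $\square$

## 4 Long chains

In this section we prove theorem 1.3. Set $N=250$, and for the moment fix a chain of length $N$. Write $z=z_N$. For a nontrivial element $g$ of $\langle s_1,\ldots,s_N\rangle$, let
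$$P(g)=\langle g,z\rangle^2/|g|^2$$
be the squared length of the projection of $z$ to the line of $g$. Thus $0\leq P(g)\leq|z|^2$. Tameness forces $P(z_k)$ to be convex as a function of $k$, in a strong sense.

**Lemma 4.1.** *Let $3\leq k\leq N-2$, and suppose that $s_1,\ldots,s_{k+2}$ is tame. Set*
$$a=P(z_{k+1})-P(z_k),\qquad b=P(z_{k+2})-P(z_{k+1}),\qquad m=P(s_{k+2}).$$
*Then $a\geq0$, $a+b\geq2m$, and $b-a\geq\sqrt{2m(a+b)}$.*

**Proof:** By lemma 3.3(ii), for $j\geq3$ the projection of $z$ to $V_j$ is a multiple of $z_j$, and so has squared length $P(z_j)$. Let $y$ be this projection for $j=k+2$, and let $\bar y$ be its component orthogonal to $V_k$. Then $\bar y$ is a multiple of $\bar z_{k+2}$, and $|\bar y|^2=a+b$. Its projection to the line of $\bar z_{k+1}$ has squared length $a$. By the two parts of lemma 3.3,
$$\langle s_{k+2},z\rangle=\langle s_{k+2},y\rangle=\langle s_{k+2},\bar y\rangle .$$
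Therefore $a=(a+b)\sin^2\alpha$ and $m=(a+b)\sin^2\beta$. Since $\beta\leq\pi/4$, the first two assertions follow. Since $2\alpha\leq\pi/2-2\beta$, we also have
$$b-a=(a+b)\cos2\alpha\geq(a+b)\sin2\beta\geq\sqrt2\,(a+b)\sin\beta=\sqrt{2m(a+b)}.\qquad\square$$

We cannot simply add up these inequalities along the chain, because most of the numbers $P(s_{k+2})$ might be negligible. Instead we use the same half twist at every step. Define
$$g_{N-2}=1,\qquad g_k=g_{k+1}\,s_{k+2}\,s_{k+3}\quad(3\leq k\leq N-3).$$
In pictures, $g_k$ moves a pair of parallel strands between positions $k+1,k+2$ and positions $N-1,N$. We need three facts about these elements.

First, $g_k$ lies in $\langle s_{k+2},\ldots,s_N\rangle$, so it commutes with $z$ and with $z_j$ for $j\leq k$. Second, the braid relation and descending induction give
$$g_ks_{k+2}g_k^{-1}=s_N.\tag{4.1}$$
Third, since $s_{k+2}s_{k+3}$ commutes with $z_{k+3}$,
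$$g_kz_{k+3}g_k^{-1}=g_{k+1}z_{k+3}g_{k+1}^{-1}.\tag{4.2}$$

**Theorem 4.2.** *Let $\omega\in\mathcal A$, and suppose that the following hold for $3\leq k\leq N-3$:*

*(A$_k$) the chain $s_1,\ldots,s_{k+2}$ is $\omega g_k$-tame;*

*(B$_k$) the chain $s_1,\ldots,s_{k+3}$ is $\omega g_k$-tame;*

*(C$_k$) the chain $s_1,\ldots,s_{k+2}$ is $\omega g_{k+1}$-tame.*

*Then*
$$\langle s_N,z\rangle_\omega^2\leq\frac{54}{(N-3)^3}\,|s_N|_\omega^2\,|z|_\omega^2 .$$

**Proof:** By changing the action we may take $\omega=1$. Passing from $\langle\ ,\ \rangle$ to $\langle\ ,\ \rangle_{g_k}$ replaces $P(h)$ by $P(g_khg_k^{-1})$. Let $m=P(s_N)$, and for $3\leq k\leq N-2$ define $a_k$, $b_k$ and $p_k$ by
$$P(g_kz_{k+1}g_k^{-1})=P(z_k)+a_k,\qquad p_k=P(g_kz_{k+2}g_k^{-1})=P(z_k)+a_k+b_k .$$

We apply lemma 4.1 to each of the three hypotheses. From (A$_k$) and (4.1) we get
$$a_k\geq0,\qquad a_k+b_k\geq2m,\qquad b_k-a_k\geq\sqrt{2m(a_k+b_k)}.\tag{4.3}$$
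For the other two we use only the conclusion $b\geq a$. From (B$_k$) and (4.2) we get
$$p_{k+1}-p_k\geq b_k.\tag{4.4}$$
From (C$_k$), and the fact that $g_{k+1}$ commutes with $z_k$ and $z_{k+1}$, we get
$$a_{k+1}\geq P(z_{k+1})-P(z_k).\tag{4.5}$$
Combining (4.4) and (4.5) gives
$$b_k\leq p_{k+1}-p_k\leq a_{k+1}+(a_{k+1}+b_{k+1})-(a_k+b_k).$$
Put $u_k=2a_k+b_k$. Then this inequality and (4.3) give
$$u_{k+1}\geq u_k+(b_k-a_k)\geq u_k+\sqrt{m\,u_k}.$$

Now $u_3\geq2m$, and $\sqrt6\,k\geq2k+1$ for $k\geq3$. It follows by induction that $u_k\geq mk^2/6$. Since $b_k\geq a_k$, we have $b_k\geq u_k/3$. Summing (4.4) therefore yields
$$|z|^2\geq p_{N-2}\geq\frac m{18}\sum_{k=3}^{N-3}k^2\geq\frac{m\,(N-3)^3}{54},$$
which is the desired inequality. $\square$

It is not enough to know that the hypotheses of theorem 4.2 usually hold, since $|s_N|_\omega$ might be enormous exactly when they fail. The two cases of theorem 3.4 rule this out. For each hypothesis, one of them lets us vary the chain while holding the relevant generator fixed.

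**Proof of theorem 1.3:** Choose $\omega\in\mathcal A/G$ and a chain of length $2N-2=498$, independently and uniformly at random. Write $\mathbb E$ for expectation, and put $c=\mathbb E\langle s_N,z\rangle_\omega$. By theorem 2.2,
$$\mathbb E|s_N|_\omega^2=L,\qquad\mathbb E|z|_\omega^2=2N(N-1)\,c,\qquad c\geq L>0.\tag{4.6}$$

Let $\chi$ be the indicator function of the failure of one particular hypothesis of theorem 4.2. We claim that
$$\mathbb E\big(\chi\,|s_N|_\omega^2\big)\leq L/(d-1).\tag{4.7}$$
Let $\omega'$ be the element $\omega g_k$ or $\omega g_{k+1}$ that appears in the hypothesis. For each fixed chain, $\omega'$ is uniformly distributed in $\mathcal A/G$, so it is independent of the chain. By (4.1), $|s_N|_\omega$ equals $|s_{k+2}|_{\omega'}$ in cases (A$_k$) and (B$_k$), and equals $|s_{k+3}|_{\omega'}$ in case (C$_k$).

In cases (A$_k$) and (C$_k$), condition on $\omega'$ and on $s_{k+2},s_{k+3},\ldots$. This determines $|s_N|_\omega$. The node $s_{k+1}$ is then uniformly distributed over $d-1$ possibilities, and by theorem 3.4(ii) failure can occur for at most one of them.

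In case (B$_k$), condition on $\omega'$ and on $s_1,\ldots,s_{k+2}$. This again determines $|s_N|_\omega$. The node $s_{k+3}$ is uniformly distributed over $d-1$ possibilities, and by theorem 3.4(i) failure occurs for at most one of them. This proves (4.7).

There are fewer than $3N$ hypotheses. We split the expectation defining $c$ according to whether they all hold. We use theorem 4.2 on the first part and (4.7) on the second, and apply the Cauchy–Schwarz inequality to both. The result is
$$c\leq(\delta+\eta)\,\sqrt{L\cdot\mathbb E|z|_\omega^2},$$
where
$$\delta=\sqrt{\frac{54}{(N-3)^3}}<0.0019,\qquad\eta=\sqrt{\frac{3N}{d-1}}<0.0009 .$$
Squaring and using (4.6), we find
$$L\leq c\leq2N(N-1)(\delta+\eta)^2L<124500\cdot(0.0028)^2\,L<L .$$
This contradiction proves the theorem. $\square$

## 5 The examples

It remains to find closed subsets. We do this one node at a time.

**Lemma 5.1.** *Let $U\subseteq S$ be connected and not spherical, let $w\in S-U$ be joined to some node of $U$, and let $q\geq1$. If $g\in\mathcal A$ commutes with $u^q$ for all $u\in U$, then $g\in\mathcal A_{S-\{w\}}$.*

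**Proof:** We first treat the special case $U=\{u,v\}$ with $m_{uv}=m_{uw}=\infty$, which is elementary. Since $m_{uv}=\infty$, the group $\mathcal A$ is the amalgam of $\mathcal A_{S-\{u\}}$ and $\mathcal A_{S-\{v\}}$ over their intersection. The element $h=u^qv^q$ is cyclically reduced of length two, so it is not conjugate into $\mathcal A_{S-\{u\}}$. Since $m_{uw}=\infty$, the group is also the amalgam of $\mathcal A_{S-\{u\}}$ and $\mathcal A_{S-\{w\}}$. In the tree of this second splitting, $h$ fixes the vertex $\mathcal A_{S-\{w\}}$ and fixes no edge. So this is its only fixed vertex, and $g$ must fix it too.

For the general case we quote the following from [18, sections 1.2 and 2], applied to the subset $S-\{w\}$. Enlarge the diagram by a node $f$ whose only neighbor in $S$ is $w$, and by an auxiliary node $o$. Put $b_{st}=2\cos(\pi/m_{st})$ for $s\neq t$, and $b_{ss}=0$. There is a finite-dimensional graded algebra $Q=Q^0\oplus Q^1\oplus Q^2$ with a complete set of primitive orthogonal idempotents $e_i$. Each index $i$ has a *color* in $S\cup\{f,o\}$ and a weight $\mu_i>0$, and the following hold.

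1. The spaces $e_iQ^0e_j$ and $e_iQ^2e_j$ have dimension 1 if $i=j$ and dimension 0 otherwise. The numbers $n_{ij}=\dim e_iQ^1e_j$ are symmetric. If $j$ has color $t$, then the sum of $\mu_in_{ij}$ over all $i$ of color $s$ is $b_{st}\mu_j$.

2. The group $\mathcal A$ acts on the bounded homotopy category of graded projective $Q$-modules, preserving the bigraded cohomology of Hom complexes. A generator $s$ sends $E$ to the cone of the evaluation map $\bigoplus Qe_i\otimes e_iE\to E$, where the sum is over $i$ of color $s$. Its inverse is given by the dual construction.

3. The elements of $\mathcal A$ that fix every $Qe_i$ of color $f$, up to homotopy equivalence, are exactly those of $\mathcal A_{S-\{w\}}$.

Let $M=Qe_j$ with $j$ of color $f$, and let $E$ be a minimal complex representing $gM$. The generators and their inverses only add summands with colors in $S$, and passing to a minimal complex only cancels pairs of isomorphic summands. So one summand of the terms of $E$ is $M$, and all the others have colors in $S$. Let $r_i$ be the total number of shifted copies of $Qe_i$ in $E$, and let $\rho_s$ be the sum of $\mu_ir_i$ over all $i$ of color $s$.

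Let $u\in U$ and let $i$ have color $u$. Since $u$ fixes $M$, the element $u^q$ fixes $E$. By (2), it carries $Qe_i$ to a nontrivial shift of itself. So the finite-dimensional cohomology of $e_iE=\operatorname{Hom}(Qe_i,E)$ is invariant under a nontrivial shift, and must vanish.

The parts of $e_iE$ coming from $Q^0$, $Q^1$ and $Q^2$ have dimensions $r_i$, $\sum_l n_{il}r_l$ and $r_i$. By minimality, the differential maps the second part into the third and kills the third. So its rank is at most $2r_i$. Since $e_iE$ is acyclic, its dimension is twice this rank, and hence $\sum_ln_{il}r_l\leq2r_i$. Multiplying by $\mu_i$ and summing over $i$ of color $u$, we get from (1) that
$$\sum_{t}b_{ut}\rho_t\leq2\rho_u\qquad\text{for all }u\in U.\tag{5.1}$$

Because $U$ is connected and not spherical, the matrix $(b_{ut})_{u,t\in U}$ has a positive eigenvector $(\nu_u)$ with eigenvalue at least 2. Multiplying (5.1) by $\nu_u$ and summing over $U$ gives $\rho_w\sum_u\nu_ub_{uw}\leq0$. So $\rho_w=0$.

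By (1), there are now no nonzero maps between $M$ and the other summands of the terms of $E$. Thus $M$ is a direct summand of the complex $E$. But $E$ is indecomposable because $M$ is, so $E=M$. The lemma now follows from (3). $\square$

Consequently $T\subseteq S$ is closed provided that the following holds.

> $(**)$ For each $w\in S-T$ there is a connected nonspherical set $U_w\subseteq S-T-\{w\}$ that is joined to $w$ and unjoined to $T$.

Indeed, take $F$ to be the union of the $U_w$. The centralizer of the $q$th powers of its members contains $\mathcal A_T$. By lemma 5.1, it lies in $\bigcap_{w\notin T}\mathcal A_{S-\{w\}}=\mathcal A_T$.

**Proof of theorem 1.1:** Here $S=\Lambda$. Let $|T|\leq500$ and $w\notin T$. By $(*)$, some neighbor $u$ of $w$ lies outside $T$ and is unjoined to it. By $(*)$ again, $u$ has four neighbors other than $w$ with the same properties. Together with $u$ they form a subdiagram $\tilde D_4$, which we take as $U_w$. So $(**)$ holds, and theorem 1.3 applies. $\square$

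**Proof of theorem 1.2:** Let $\pi_m$ be the probability of the label $m$, and fix a large graph $\Lambda$. Choose $\lfloor n/|\Lambda|\rfloor$ disjoint sets of $|\Lambda|$ nodes. Each of them is a copy of $\Lambda$ with a fixed positive probability, independently of the others. So with probability tending to 1 the diagram contains $\Lambda$ as a full subdiagram.

Now fix $T$ with $|T|\leq500$ and $w\notin T$, and choose $\lfloor(n-501)/3\rfloor$ disjoint triples among the other nodes. Consider the event that a given triple is a subdiagram $\tilde A_2$ that is joined to $w$ and unjoined to $T$. These events are independent, and each has probability at least $\pi_3^4\pi_2^{1500}$. So the probability that none occurs is exponentially small in $n$. There are only polynomially many pairs $(T,w)$. Hence with probability tending to 1, condition $(**)$ holds for every such $T$, and theorem 1.3 applies.

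If $\pi_\infty>0$ we may use pairs $\{u,v\}$ with $m_{uv}=m_{uw}=\infty$ in place of triples. Then only the elementary case of lemma 5.1 is needed. $\square$

We end with some things that the method does not do. Our examples are enormous, and we have not tried to optimize the constants. More seriously, the proof of (4.7) needs the diagram to branch many ways on both sides of each edge of a chain. So it does not apply when the diagram is a tree, and in particular it does not decide whether $\mathcal A(D_n)$ or $\mathcal A(\tilde D_n)$ is itself virtually CAT(0). Nor does it decide this for the group of [17]. Lemmas 2.1, 3.1 and 3.2 do hold for geometric actions of finite-index subgroups of $\mathcal A(\tilde D_n)$, with the same proofs, and it would be interesting to know whether they alone lead to a contradiction.
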